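\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Om}{\Omega}
\newcommand{\pl}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}^1}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cof}{\operatorname{cof}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{propo}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{problem}{Problem}

\title{The singular set and the Euler--Lagrange equations\\ in Newton's problem of minimal resistance\\ for convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Newton's problem of minimal resistance in the class of all convex bodies with a given base and height. Numerical experiments suggest that an optimal body is spanned by smooth singular curves, which are joined by developable surfaces. We prove, for every base and every height, that near almost every singular point of the lateral surface (with respect to length) the singular set is a single $C^{1,1}$ curve with a $C^{1,1}$ developable surface on each side. These curves are dense among the singular points and among the extreme points of the lateral surface. They satisfy an explicit system of ordinary differential equations, which plays the role of the Euler--Lagrange equations. If the base is smooth and positively curved, for instance a disc, then such curves do occur, and for every $k$ the curves and the surfaces are of class $C^k$ near almost every singular point.
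\end{abstract}

\begin{quote}
{\small {\bf Mathematics subject classifications:} 49Q10, 49K30, 49N60, 52A15}
\end{quote}
\begin{quote}
{\small {\bf Key words and phrases:} Newton's problem of minimal resistance, convexity constraint, singular set, developable surfaces, regularity.}
\end{quote}

\section{Introduction}

{\bf 1.1.} Let a body be placed in a parallel flow of non-interacting particles that bounce off it elastically. If the front surface of the body is the graph of a function $u$ on a planar domain $\Om$, and no particle hits the body twice, then the drag is proportional to
$$
F(u)=\int_\Om f(\nabla u)\,dx,\qquad f(\xi)=\frac1{1+|\xi|^2}.
$$
Newton \cite{N} minimized $F$ among convex bodies of revolution with a given height. Plakhov \cite{P1} compared the four classes that arise when convexity and symmetry are kept or dropped, and found the infimum in the widest one, where only the single impact condition remains. The problem for convex bodies without symmetry, posed by Buttazzo and Kawohl \cite{BK}, is still open; see the survey \cite{B}.

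In this problem a solution exists \cite{BFK}, and it differs from Newton's body \cite{BrFK}. Its Hessian is degenerate wherever it is of class $C^2$ \cite{BrFK}, and its extreme points lie in the closure of its singular set \cite{P3}. The singular set therefore determines the solution. In the computations of \cite{LO,W} this set consists of curves, which are joined by developable surfaces. Special classes of bodies of this kind were studied in \cite{LP,LZ}, and in \cite{LZ} a differential equation was found for a single planar curve joined to a circular base. For the actual solutions much less is known. The main result on the singular set is a pair of inequalities for the dihedral angle at a ridge point \cite{P4}. As noted in \cite{P3}, it was not known whether a solution is of class $C^2$ on any open set. The classical Euler--Lagrange equation is not available either \cite{LWZ}.

Here we show that the picture seen in the computations is correct near almost every singular point, and we find the equations that govern it.
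\vspace{2mm}

{\bf 1.2.} Let $\Om\subset\RR^2$ be a bounded open convex set and $M>0$. We turn the body so that its front surface is the graph of a convex function. Let $C_{\Om,M}$ be the class of lower semicontinuous convex functions $u:\bar\Om\to[0,M]$, extended by $+\infty$ outside $\bar\Om$.

\begin{problem}\label{pr}
Minimize $F(u)$ over $u\in C_{\Om,M}$.
\end{problem}

Throughout, $u$ is an arbitrary solution and $v$ is its Legendre transform. Thus $\pl v(\xi)$ is the set over which the support plane with gradient $\xi$ touches the graph of $u$. We call $T=\pl v(0)$ the {\it nose} and put $G=\Om\setminus T$. A point $x$ is called {\it extreme} if $(x,u(x))$ is an extreme point of the epigraph of $u$; the same word is used for $v$. By $\HH$ we denote the length.

\begin{definition}
A singular point $x\in\Om$ is a {\it ridge point} if $\pl u(x)$ is a segment $[\xi_-,\xi_+]$; this segment is called the {\it jump} at $x$. The other singular points, which are at most countably many, are {\it conical}. A {\it ruling} is a nondegenerate segment $\pl v(\xi)$, $\xi\ne0$, at whose interior points $u$ is differentiable.
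\end{definition}

To the two ends of a jump we assign the numbers $E_\pm=E(\xi_\pm,\xi_\mp)$, where
$$
E(\xi,\xi')=\frac{f(\xi)+f'(\xi)\cdot(\xi'-\xi)-f(\xi')}{|\xi'-\xi|}.
$$
We use three known facts about Problem \ref{pr}.
\begin{itemize}
\item[(K1)] $|\nabla u|\ge1$ at the regular points of $G$ \cite{BFK}. Hence $|\xi|\ge1$ for each extreme point $\xi$ of $\pl u(x)$, $x\in G$.
\item[(K2)] On the jump at any ridge point, $f$ is not smaller than the affine function that agrees with $f$ at $\xi_\pm$. This is Theorem 1 of \cite{P4}, in the form of case (i) of Lemma 1 there.
\item[(K3)] If $\pl\Om$ is of class $C^1$, then $u=M$ on $\pl\Om$ \cite{P2}.
\end{itemize}

\begin{definition}\label{d rib}
A point of $G$ is a {\it rib point} if it has a neighborhood $U$ with the following properties. The singular points in $U$ form a $C^{1,1}$ arc $\gamma$ that passes through the point and divides $U$ into two parts $U_\pm$. Further,

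(a) $u$ is of class $C^{1,1}$ in each part up to $\gamma$, and its limiting gradients $\xi_\pm$ on $\gamma$ satisfy $E_\pm>0$;

(b) each point of $U_\pm$ lies on a segment on which $u$ is affine and which starts on $\gamma$ transversally, and the unit normals $n$ of these segments satisfy $f''(\xi_\pm)(n,n)\ge\text{const}>0$.

The connected components of the set of rib points are called {\it ribs}.
\end{definition}

\begin{theorem}\label{t1}
For every base $\Om$, every height $M$ and every solution $u$,

(a) $\HH$-almost every singular point in $G$ is a rib point;

(b) every singular point and every extreme point in $G$ is a limit of rib points.
\end{theorem}

Thus an optimal body is the closed convex hull of at most countably many $C^{1,1}$ curves, its nose, and its part lying over $\pl\Om$.

\begin{theorem}[Euler--Lagrange equations]\label{t2}
Let a rib $\gamma$ be parameterized by arc length. Then almost every point of $\gamma$ is an end of two rulings, with gradients $\xi_+$ and $\xi_-$. If $l_\pm$ are their lengths and $n_\pm$ are their unit normals with $n_\pm\cdot\dot\gamma>0$, then
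\begin{equation}\label{EL}
\dot\gamma\cdot(\xi_+-\xi_-)=0,\qquad
\dot\xi_\pm=\frac{2E_\pm}{l_\pm\,f''(\xi_\pm)(n_\pm,n_\pm)}\;n_\pm .
\end{equation}
\end{theorem}

\begin{theorem}\label{t3}
Suppose that $\pl\Om$ is of class $C^\infty$ and has positive curvature. Then $u$ has at least one rib. For $\HH$-almost every rib point, each of its two rulings ends on a rib or on $\pl\Om$, and for every $k$ the neighborhood $U$ can be chosen so that $\gamma$ is of class $C^k$ and $u$ is of class $C^k$ in $U_\pm$ up to $\gamma$.
\end{theorem}

\begin{remark}
Suppose that the level lines of $u$ are concentric regular polygons with parallel sides. If $\rho$ is the inradius of a level line and $p$ is the slope on it, then (\ref{EL}) reduces to $\rho p/(1+p^2)^2=\text{const}$. This is the equation of Newton's profile.
\end{remark}

\begin{remark}
These theorems do not determine the optimal shape. We do not prove that the number of ribs is finite, and we do not describe the points where ribs end.
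\end{remark}

{\bf 1.3.} The proofs rest on a balance law. The measure $\operatorname{div}f'(\nabla u)$ is positive on rulings and negative on jumps, and each half of a ruling is exactly compensated by the adjacent end of a jump. Optimality conditions localized on the segments of a graph go back to Rochet and Chon\'e \cite{RC}, who dealt with a convex functional. Here we have to vary $u$ and $v$ at the same time, and we do so by interpolating Moreau envelopes \cite{Mo}. The estimate in Lemma \ref{l tri} is akin to the inequalities of Plakhov and Protasov \cite{PP} for concave functions.

The balance law and two geometric lemmas are proved in Section 2. In Section 3 we show that the inequalities $E_\pm\ge0$, which express (K2), are strict almost everywhere. Theorems \ref{t1} and \ref{t2} are proved in Section 4, and Theorem \ref{t3} in Section 5. The letters $C$ and $c$ stand for positive constants that may change from line to line.

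\section{The balance law}

\subsection{Two families of variations}

Let $\Gamma=\{(x,\xi):\xi\in\pl u(x)\}$ and $\Psi(w)=\min_x\big(u(x)+|w-x|^2/2\big)$. By \cite{Mo}, the map $u\mapsto\Psi$ is an order-preserving bijection between proper closed convex functions and functions satisfying $0\le D^2\Psi\le I$. The envelopes of $u$ and $v$ add up to $|w|^2/2$. The formula $w=x+\xi$ identifies $\Gamma$ with the $w$-plane, and $\xi=\nabla\Psi(w)$. We regard rulings and jumps also as segments in this plane.

Define a signed measure on $\Gamma$ by
$$
\nu=d(f_{\xi_1})\wedge dx_2+dx_1\wedge d(f_{\xi_2})
=\operatorname{tr}\big[\cof(I-D^2\Psi)\,f''(\nabla\Psi)\,D^2\Psi\big]\,dw .
$$
Its density is bounded. Its image in the $x$-plane is $\operatorname{div}f'(\nabla u)$, and its image in the $\xi$-plane is $\cof f'':D^2v$. By the first expression, a linear change of the variable $x$ changes $\nu$ only by a constant factor. For a Borel set $A\subset\Gamma$ we have
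\begin{equation}\label{slice}
|\nu|(A)\le C\int_A(d\xi_1\wedge dx_2+dx_1\wedge d\xi_2).
\end{equation}
The first term on the right is the integral over $x_2$ of the measure of the set of values taken by $\xi_1$ on the corresponding slice of $A$, and similarly for the second term.

\begin{lemma}\label{l var}
(a) Let $\cA$ be a compact set of pairs $(\xi',h)$, where $h$ is an affine function of $x$ that is negative on $\pl v(\xi')\cap\pl\Om$. Let $H(x,\cdot)$ be the least nonnegative concave function on $\pl u(x)$ such that $H(x,\xi')\ge h(x)$ whenever $(\xi',h)\in\cA$ and $\xi'\in\pl u(x)$. Then $\int H\,d\nu\le0$.

(b) Let $\cA$ be a compact set of pairs $(x',h)$, where $x'\in G$ and $h$ is an affine function of $\xi$. Let $H(\cdot,\xi)$ be the least nonnegative concave function on $\pl v(\xi)$ such that $H(x',\xi)\ge h(\xi)$ whenever $(x',h)\in\cA$ and $x'\in\pl v(\xi)$. Then $\int H\,d\nu\ge0$.
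\end{lemma}

\begin{proof}
By the area formula, $F(u)=\int f(\nabla\Psi)\det(I-D^2\Psi)\,dw$. Let $\Psi_0$ be the envelope of the function equal to $0$ on $\bar\Om$ and to $+\infty$ elsewhere. The class $C_{\Om,M}$ corresponds to the conditions $\Psi_0\le\Psi\le\Psi_0+M$, $0\le D^2\Psi\le I$, which define a convex set.

Let $\tilde\Psi$ be admissible and let $\delta=\tilde\Psi-\Psi$ have compact support. The derivative of $F$ along $\Psi+\lambda\delta$ at $\lambda=0$ equals $-\int\delta\,d\nu$. For smooth $\Psi$ with $0<D^2\Psi<I$ this is the usual first variation, since the variation of $u$ at $x(w)$ is $\delta(w)$. The general case follows by approximating $D^2\Psi$ boundedly almost everywhere. Hence
\begin{equation}\label{VI}
\int(\tilde\Psi-\Psi)\,d\nu\le0 .
\end{equation}

To prove (a), take
$$
u_\ve(x)=\max\Big\{u(x),\ \max_\cA\big(\xi'\cdot x-v(\xi')+\ve h(x)\big)\Big\}.
$$
For small $\ve$ this function equals $u$ outside a fixed compact subset of $\Om$. So it is admissible, and $\Psi_\ve-\Psi$ is supported in a fixed compact set. Write $u_\ve$ as a maximum over convex combinations of affine functions, and exchange this maximum with the minimum in the definition of $\Psi_\ve$. For $\ve=0$ the optimal combinations at $w=x+\xi$ are those made of planes that support the graph at $x$ and have mean gradient $\xi$. The rule for differentiating a maximum now gives $(\Psi_\ve-\Psi)/\ve\to H$, pointwise and boundedly. It remains to apply (\ref{VI}).

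For (b), perform the same operation on $v$. This amounts to adding to the epigraph of $u$ the points $(x'+\ve\nabla h,\ u(x')-\ve h(0))$, which is allowed because $x'\in G$. Now $(\Psi_\ve-\Psi)/\ve\to-H$. Lemma \ref{l var} is proved.
\end{proof}

\subsection{Rulings and jumps}

For a jump $[\xi_-,\xi_+]$, let $e$ be the unit vector along $\xi_+-\xi_-$, and let $\phi$ be the difference between $f$ and its affine interpolant on the jump.

\begin{lemma}\label{l chord}
(a) $\phi>0$ inside the jump, $E_\pm\ge0$, $E_++E_->0$, and $f''(e,e)<0$ at some interior point.

(b) If $E_\pm>0$, then $\phi$ has a single critical point on the jump, and $\phi''<0$ at it.

(c) If $E_+=0$, then $f''(\xi_+)(e,e)>0$ and $|\xi_-|<|\xi_+|$.
\end{lemma}

\begin{proof}
On a line, $f$ has the form $g(\tau)=1/(b^2+\tau^2)$. So $\phi$ has at most three zeros, counted with multiplicity. Since $\phi\ge0$ by (K2) and $E_\pm=\mp\phi'(\xi_\pm)$, this gives (a) and the first claim in (c). The function $g'$ takes each value at most twice, counted with multiplicity, and this gives (b). In case (c) we have $\tau_+>0$, since otherwise $g$ would be convex on $[\tau_-,\tau_+]$. The slope $g'(\tau_+)$ of the chord is then negative, so $f(\xi_-)>f(\xi_+)$.
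\end{proof}

\begin{lemma}\label{l dis}
The ends of rulings and jumps form a null set in the $w$-plane. On the rulings and on the jumps, respectively,
\begin{equation}\label{dis}
\nu=f''(\xi)(n,n)\,d\sigma\,|d\xi|\qquad\text{and}\qquad \nu=f''(\xi)(e,e)\,d\sigma\,d\HH(x).
\end{equation}
Here $\sigma$ is the length along a segment, $n$ is the unit normal to a ruling, and $|d\xi|$ is the length of the set of gradients of the rulings. The differential $d\xi$ is parallel to $n$.
\end{lemma}

\begin{proof}
The rulings are pairwise disjoint segments in the $w$-plane. Split them into countably many families, so that all the segments of a family cross a fixed line transversally and extend beyond it by a fixed distance on both sides. Since they do not meet, their direction $d(\tau)$ is a Lipschitz function of the crossing point $w_0(\tau)$. Each family is thus parameterized as $w=w_0(\tau)+\sigma d(\tau)$, and by Fubini's theorem the ends form a null set.

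The gradient $\xi=\xi(w_0(\tau))$ is Lipschitz in $\tau$ and independent of $\sigma$. Since $D^2\Psi$ is symmetric and $D^2\Psi\,d=0$, we have $D^2\Psi=\lambda\,n\otimes n$. Hence $\nu=\lambda f''(n,n)\,dw$ and $\lambda\,dw=|d\xi/d\tau|\,d\tau\,d\sigma$. For jumps the argument is the same, with $I-D^2\Psi$ in place of $D^2\Psi$.
\end{proof}

We call the ends of rulings and jumps, regarded as points of $\Gamma$, {\it corners}. Let $m_R$ be the measure obtained by moving one half of the $\nu$-mass of each ruling to each of its ends. Let $m_J$ be the measure that gives the weight $E_\pm\,d\HH(x)$ to the ends $(x,\xi_\pm)$ of the jumps. By (\ref{dis}) and integration by parts, if $h$ is affine on each ruling of a family, then the integral of $h\,d\nu$ over the family equals the integral of $h\,dm_R$ over its ends. For a family of jumps the same is true with $-m_J$ in place of $m_R$.

A {\it straight edge} is a segment in $G$ consisting of singular points, on which $u$ is affine.

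\begin{lemma}[Balance law]\label{l bal}
(a) There are no straight edges.

(b) Over $G$, the measure $\nu$ is carried by rulings and jumps, and it is nonnegative on the rulings.

(c) $m_R=m_J$ over $G$, and $m_R=0$ over $T\cap\Om$.
\end{lemma}

\begin{proof}
Two-dimensional sets $\pl u(x)$ and $\pl v(\xi)$ give countably many convex sets in the $w$-plane, and $\nu$ vanishes on them. We disregard these sets.

(a) The interior points of a straight edge are ridge points with a common jump. Apply Lemma \ref{l var}(b) to one such point, with $h=1$ at one end of the jump and $h=0$ at the other. Then $H$ is the product of $h$ and a tent function on the edge, and we get $E_+\le0$ and $E_-\le0$. This contradicts Lemma \ref{l chord}.

(b) Apart from rulings, jumps and null sets, there remain the points where both $\pl u(x)$ and $\pl v(\xi)$ are singletons. For a compact set $A$ of such points, both parts of Lemma \ref{l var} with $h=1$ give $H=1_A$. So $\nu(A)=0$. Next, apply Lemma \ref{l var}(b) with $h=1$ to the midpoints of a compact family of rulings. Then $H$ is a tent function on each of them, and by (\ref{dis}) the family has nonnegative mass.

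(c) Take a compact family of rulings of small diameter, with a continuously marked end lying over $\Om$. Let $A$ be the set of marked corners. Apply Lemma \ref{l var}(a) with $h=1$ at the marked end and $h=-\eta$ at the other end. Then $H=\max\{h,0\}$ on these rulings. On a jump having an end in $A$, the function $H$ is affine and equals $1_A$ at the ends. Elsewhere $H=0$, up to the sets that we disregard. Letting $\eta\to0$, we get $m_R(A)\le m_J(A)$. By inner regularity, $m_R\le m_J$ over $\Om$. The same argument with Lemma \ref{l var}(b) and families of jumps gives $m_J\le m_R$ over $G$.

Finally, a jump at a point of $T$ contains $0$. If it has the form $[0,\xi]$, then $|\xi|=1$ by (K1) and (K2), and $E(\xi,0)=0$. If $0$ is an interior point of the jump, then $T$ is a point or a segment perpendicular to the jump, and no ruling ends at an interior point of this segment. So $m_R=0$ over $T\cap\Om$. Lemma \ref{l bal} is proved.
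\end{proof}

In particular, at almost every ridge point of $G$, each end of the jump with $E>0$ is also the end of a ruling with $f''(n,n)>0$. Such a ruling is not perpendicular to the jump, since it would otherwise be a straight edge.

\subsection{Two geometric lemmas}

Put $B=\cof f''$; the rows of this matrix are divergence free. Suppose that a convex function $\tilde v$ equals $v$ outside a compact set not containing $0$, and let $\delta=\tilde v-v$. Then the transform $\tilde u$ of $\tilde v$ is admissible. Since $F(u)=\int f\det D^2v$ in the sense of Monge--Amp\`ere measures, mollification and integration by parts give
\begin{equation}\label{dual}
F(\tilde u)-F(u)=-\frac12\int B(\nabla\tilde v+\nabla v,\nabla\delta)\,d\xi
=\frac12\int\delta\;B:(D^2\tilde v+D^2v).
\end{equation}

\begin{lemma}\label{l tri}
Let $A$ be a symmetric matrix and $n$ a unit vector with $A(n,n)>0$. For every small $\beta>0$ there is $\eta_0>0$ with the following property. Let $D$ be a closed isosceles triangle whose lateral sides have slope $\beta$ relative to the base, and whose base has a normal within $\eta_0$ of $n$.

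(a) Suppose that $D\subset G$, that $u$ is affine on the base, and that $|f''-A|\le\eta_0$ on the convex hull of the subgradients of $u$ near $D$. Then each interior point of $D$ lies on a segment that joins the lateral sides and on which $u$ is affine.

(b) The same conclusion holds for $v$, provided that $0\notin D$, that $v$ is affine on the base, and that $|B+A|\le\eta_0$ in $D$.
\end{lemma}

\begin{proof}
(a) Let $y_1$ be the coordinate along the base and $y_2$ the perpendicular one. Let $\bar u$ be the largest convex function that equals $u$ outside the interior of $D$, and put $\delta=\bar u-u\ge0$. The function $\bar u$ is admissible. By monotonicity, its gradients in $D$ belong to the convex hull mentioned in (a). It has no extreme points inside $D$ and it is affine on the base. Therefore each interior point $y$ lies on a chord that joins the lateral sides and on which $\bar u$ is affine. This chord has a direction $(1,k)$ with $|k|\le\beta$. We have to show that $\delta=0$.

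The point $y\pm(h,0)$ is the midpoint of $y\pm2h(1,k)$ and $y\mp(0,2hk)$. Comparing second differences, we get $\bar u_{11}\le2\beta^2\bar u_{22}$ as measures. For small $\beta$ and $\eta_0$ it follows, by mollification, that $\operatorname{div}f'(\nabla\bar u)\ge0$ inside $D$.

The function $\delta$ is concave and nonnegative on the chord, so $|\delta_1+k\delta_2|\le\delta/d_1$. Here $d_1$ is the distance in $y_1$ from $y$ to the nearer end of the chord. The distance $d_2$ in $y_2$ from $y$ to the lateral sides is at most $2\beta d_1$. By Hardy's inequality, $\|\delta/d_2\|\le2\|\delta_2\|$ in $L^2(D)$. Hence $\|\delta_1\|\le5\beta\|\delta_2\|$. Taylor's formula now gives
$$
0\ge F(u)-F(\bar u)\ge-\int_Df'(\nabla\bar u)\cdot\nabla\delta+\frac12\int_D\big(A(\nabla\delta,\nabla\delta)-\eta_0|\nabla\delta|^2\big)\ge c\|\delta_2\|^2,
$$
and so $\delta=0$.

(b) Define $\bar v$ and $\delta$ in the same way. By (\ref{dual}),
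$$
F(u)-F(\bar u)=-\int\delta\,B:D^2\bar v-\frac12\int B(\nabla\delta,\nabla\delta),
$$
where $\bar u$ is the transform of $\bar v$. The same estimates apply. Lemma \ref{l tri} is proved.
\end{proof}

In particular, the interior points of a ruling with $f''(n,n)>0$ have neighborhoods free of extreme points.

\begin{lemma}\label{l curve}
Let $x_0\in G$ be a ridge point, and let $\xi^\circ$ be an interior point of its jump with $f''(\xi^\circ)(e,e)<0$. Take orthonormal coordinates $(s,t)$ with the $t$-axis along $e$. There is $c>0$ such that for every small $\eta>0$ the following holds in a neighborhood of $x_0$. All subgradients lie within $\eta$ of the jump. There is a curve $\gamma$ through $x_0$, which is the graph of a $C\eta$-Lipschitz function of $s$, such that at every point of $\gamma$ the set $\pl u$ contains vectors with $\xi_t=\xi_t^\circ+c$ and with $\xi_t=\xi_t^\circ-c$.
\end{lemma}

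\begin{proof}
The first claim is the upper semicontinuity of $\pl u$. The function $v$ is affine on the jump, and $-B(e^\perp,e^\perp)=-f''(e,e)>0$ at $\xi^\circ$. Apply Lemma \ref{l tri}(b) to the two triangles based on a short piece of the jump centered at $\xi^\circ$. We find that each $\xi$ near $\xi^\circ$ lies on a segment on which $v$ is affine and along which $\xi_t$ varies by at least $2c$ in each direction. A set $\pl u(x)$ that contains $\xi$ contains this whole segment.

On each line $s=\text{const}$ near $x_0$ there is a point with a subgradient satisfying $\xi_t=\xi^\circ_t$. By the above, $\pl_tu$ jumps there across $[\xi_t^\circ-c,\xi_t^\circ+c]$, so the point is unique. These points form $\gamma$. For two of them, the inequality $(\xi-\xi')\cdot(x-x')\ge0$ with suitable $\xi$, $\xi'$ gives $2c|t-t'|\le2\eta|s-s'|$.
\end{proof}

\section{Strict inequalities at ridge points}

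\begin{propo}\label{prop}
$E_+>0$ and $E_->0$ at $\HH$-almost every ridge point of $G$.
\end{propo}

Suppose, on the contrary, that $E_+=0$ on a set $S$ of positive length. We magnify the side $+$ near a typical point of $S$. Rulings and jumps link up there into polygonal lines. We show that such lines must pass close to $S$ everywhere, because otherwise a variation would lower the resistance. Then we show that a conservation law forbids this.

\subsection{Normalization}

By \cite{A}, we may assume that $S$ lies on a $C^2$ curve and that the jumps are normal to it. We have $E_->0$ on $S$. So almost every point of $S$ is the end of a ruling with gradient $\xi_-$ and with $f''(\xi_-)(n,n)>0$, and this ruling is transversal to the curve.

Passing to a subset, we may assume that these rulings depend continuously on the point and belong to one of the families in the proof of Lemma \ref{l dis}. They are disjoint, so the parameter $\tau$ is a monotone function of the arc length. Hence $\xi_-$ is differentiable along $S$ almost everywhere. Since $m_R=m_J$, its derivative is nonzero, and it is parallel to $n$. Passing to a subset again, we may assume that $\xi_-$ is the restriction of a $C^1$ map. The same is then true of $\xi_+$, by Lemma \ref{l chord}(c) and the implicit function theorem applied to the equation $E_+=0$.

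Take a density point of $S$ as the origin. Subtract from $u$ its supporting affine function with gradient $\xi_+$, and replace $f$ by
$$
\hat f(\xi)=f(\xi_++\xi)-f(\xi_+)-f'(\xi_+)\cdot\xi .
$$
Neither $\nu$ nor the effect of compactly supported variations is changed. By (K1), the form $f''(\xi_+)$ is indefinite. By Lemma \ref{l chord}(c), there are linear coordinates $x=(s,t)$ in which, up to a positive factor,
$$
\hat f(\xi)=\tfrac12(\xi_t^2-\xi_s^2)+O(|\xi|^3),\qquad \xi_-(0)=(0,-\alpha),\quad\alpha>0 .
$$
On $S$ we have $t=O(s^2)$ and $\xi_+(s)=(ps,qs)+o(s)$, where $p\ge0$ by monotonicity. Differentiating the equation $E_+=0$, we get
\begin{equation}\label{q}
\hat f'(\xi_-)\cdot\dot\xi_-=-\alpha q .
\end{equation}

We claim that $q\ne0$. Otherwise, on the line through $\xi_-$ with direction $\dot\xi_-$, the function $\hat f$ has a double zero at $\xi_-$ and is positive on both sides of it. Return for a moment to the original variables, rotated so that $\xi_+=(b,0)$. Then $(1+b^2)^2(1+|\xi|^2)\hat f$ is the cubic polynomial
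$$
(\xi_1-b)^2(2b\xi_1+b^2-1)-\xi_2^2(1+3b^2-2b\xi_1).
$$
The set $\{\hat f>0,\ \xi_1<b\}$ is bounded, and $\hat f=0$ on its boundary. Since $|\xi_-|<b$, our line enters this set on both sides of $\xi_-$, and it has to leave it. So the cubic has four zeros on the line, which is impossible.

After a reflection and a dilation we may assume that $q>0$ and $p+q=1$. Put
$$
u_\ve(x)=\ve^{-2}u(\ve x),\qquad f_\ve(\xi)=\ve^{-2}\hat f(\ve\xi).
$$
In the rest of this section $x$, $\xi$, $w$, $\Psi$, $\nu$, $S$ and $\xi_\pm$ refer to $u_\ve$ and $f_\ve$, except that $\dot\xi_-$ and (\ref{q}) keep their meaning. The symbol $o(1)$ denotes a quantity tending to zero with $\ve$, for a fixed bounded region. On such a region of the $w$-plane,
\begin{equation}\label{wave}
\nu=(\Psi_{tt}-\Psi_{ss}+o(1))\,dw .
\end{equation}

We have $u_\ve\ge\max\{0,-\alpha t/\ve\}$. On $S$ we have $t=O(\ve)$ and $u_\ve=ps^2/2+o(1)$. For each $R$, in the layer $|s|\le R$, $|t|\le R\ve$,
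\begin{equation}\label{layer}
u_\ve\le C,\qquad|\xi_s|\le C,\qquad\xi_t\ge-\alpha/\ve-C .
\end{equation}
Indeed, the first bound follows from convexity and the Lipschitz bound $C/\ve$. The second follows from the first by convexity in $s$. The third follows from monotonicity, by comparison with the point at distance $1$ on the ruling that starts at the origin. Further, the function $u_\ve+\alpha t/(2\ve)$ is at least $\alpha|t|/(2\ve)$. So on each vertical line with $|s|\le R$,
\begin{equation}\label{mid}
\text{$\pl_tu_\ve$ passes the value $-\alpha/(2\ve)$ at a point with $|t|\le C\ve$.}
\end{equation}

\subsection{A flow along the segments}

Let $L$ be the line $\{((1+p)s,\ qs)\}$ in the $w$-plane. The {\it height} of a point is its signed vertical distance from $L$. The jumps over $S$ are almost vertical segments of length of order $1/\ve$, which hang down from points within $o(1)$ of $L$. In a bounded region they fill the half-plane below $L$, up to area $o(1)$. Put
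$$
\Phi=\xi_s+\xi_t-s-t,\qquad z=w_s+w_t .
$$
The function $\Phi$ is uniformly Lipschitz in $w$, and $\Phi=o(1)$ on $L$. On each ruling and each jump, $\Phi$ is affine and $|d\Phi|=|dz|$.

Consider a jump that meets a bounded region. Before rescaling, it lies within $o(1)$ of the jump at the origin and passes within $o(1)$ of the end $\xi_+$. Since $\hat f>0$ inside the jump at the origin, (K2) leaves two possibilities. Either our jump is {\it long}, that is, close to the whole jump at the origin, or it is {\it short}, that is, of length $o(1)$ before rescaling.

The long jumps at points outside $S$ are negligible. They cover area $o(1)$ below $L$. Being disjoint and extending far downward, they also cover area $o(1)$ above $L$. Each vertical line in the $x$-plane carries at most one long jump, so their points form a set of length $o(1)$. By (\ref{mid}) and (\ref{layer}), the lower end of such a jump lies, before rescaling, within $C\ve$ of the jump at the origin, on which $\hat f\ge0$. If the upper end is in a bounded region, the rescaled value of $E$ at it is therefore at most $C$. Thus the upper ends of all long jumps have $m_J$-measure $o(1)$ in a bounded region.

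Let $\cF$ be the family of those short jumps, and those rulings with $f_\ve''(n,n)>0$, that contain a point of height greater than $-1$. Give each of them the weight $\mu$ that $m_J$ or $m_R$ assigns to its end of smaller height. In every bounded region the following properties hold.
\begin{itemize}
\item[(F1)] The segments have slopes at most $1+o(1)$ in absolute value, and they stay above the height $-2$. The part of a segment below a height $H$ has length at most $C_H$.
\item[(F2)] On the segments, $\nu$ is obtained by spreading the mass $2\mu$ uniformly on each ruling and the mass $-2\mu$ on each jump, up to an error $o(1)\,dw$. The parts of the segments below $L$ have area $o(1)$. Above $L$, the mass of $|\nu|$ outside the segments is $o(1)$.
\item[(F3)] The weights of the right ends of rulings and of the left ends of jumps define measures that differ by $o(1)$ in total variation. The same holds with left and right exchanged.
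\end{itemize}

In (F1), the bound on slopes follows from $f_\ve''(n,n)>0$ for rulings and from (K2) for jumps. The segments cannot cross the jumps over $S$, so their parts below the height $-1/2$ have length $o(1)$. Below the height $H$ we have $|\Phi|\le C_H$, so $z$ varies by at most $C_H$ on a segment. Since $z$ and the height are independent coordinates, the length is bounded.

Property (F2) follows from (\ref{dis}) and Lemma \ref{l bal}(b), because $f''_\ve$ is constant up to $o(1)$ on a short jump. For the same reason, the weights $m_J$ at the two ends of short jumps differ by $o(1)$ times the area covered by these jumps.

Property (F3) is the equality $m_R=m_J$, with four sources of error. The first is the long jumps, which were estimated above. The second is the higher ends of short jumps. These jumps have bounded length by (F1), so the preceding remark applies. The third is the segments left out of $\cF$ because they are too low. At the corners involved, the segments have length $o(1)$ and cover area $o(1)$. The fourth is the corners from which the ruling and the jump both go to the right, or both to the left. By monotonicity they form an angle of at least $\pi/2$, so their slopes are $1+o(1)$ and $-1+o(1)$. The one going down has bounded length by (F1), and the density of $\nu$ on it is $o(1)$. Thus each error is $o(1)$.

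We regard $\mu$ as a flow from left to right, whose sources and sinks have total mass $o(1)$. Let $\Theta(w)$ be the total weight of the segments of $\cF$ that cross the vertical half-line below $w$. It is continuous in the vertical direction, since $\nu$ has no mass on a single segment. Segments of $\cF$ can cross a line of slope $\pm2$ in one direction only. Hence
\begin{equation}\label{cone}
\Theta(w)\le\Theta(w')+o(1)\qquad\text{if}\quad w_t'-w_t\ge2|w'_s-w_s| .
\end{equation}

\subsection{A lower bound for the flux}

\begin{lemma}\label{l flux}
There is $c_0>0$ such that $\liminf_{\ve\to0}\Theta(w)\ge2c_0$ at every point $w$ of height $1$.
\end{lemma}

\begin{proof}
Otherwise $\Theta(w_k)\to0$ for some points $w_k$ of height $1$ and some $\ve_k$, which can be taken as small as we please once $w_k$ is chosen. By (\ref{cone}), $\Theta\to0$ uniformly in a disc of fixed radius centered at the point of $L$ below $w_k$.

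Let $\varphi$ be a Lipschitz function supported above $L$ in the concentric disc of half the radius. The mean of $\varphi$ over a segment differs from the half-sum of its values at the ends by at most $C$ times the length of the segment within the larger disc. The values at the ends cancel by (F3). So by (F2),
$$
\Big|\int\varphi\,d\nu\Big|\le C\sup\Theta+o(1)\to0 .
$$
Move the origin to a point of $S$ corresponding to the center of the disc, and normalize as in Section 3.1. Since $\ve_k$ is arbitrarily small, this changes $p$, $q$, $\alpha$ and the coordinates only by $o(1)$. We may thus assume that the center is the origin.

By (\ref{wave}), any limit of the functions $\Psi$ satisfies the wave equation in a half-disc above $L$. It therefore has the form $\Psi_1(w_s+w_t)+\Psi_2(w_s-w_t)$, with $\Psi_2$ convex. The values of $\nabla\Psi$ on $L$ give
$$
2\Psi_1'(2s)=s,\qquad 2\Psi_2'(2ps)=(p-q)s .
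$$
Hence $p\ge q$, and the limit is determined near the origin. In terms of $u_\ve$ this means that, for some $\rho>0$,
$$
u_\ve\to u_0=\tfrac q2(s+t)^2+\tfrac{p-q}2(s^2+t^2)
$$
locally uniformly in $\{|s|<2\rho,\ 0<t<2\rho\}$.

Put $a=s+t$, $r=\rho/4$, $\theta=\max\{r-t,0\}$, and
$$
\delta=\beta\big(A_1(\omega a)\,\theta^4+A_2(\omega a)\,\theta^5\big).
$$
Here $A_1,A_2\ge0$ are smooth functions supported in $(-r,r)$, with $\int A_1A_2'<0$. Passing to the coordinates $(a,t)$, we find that
\begin{equation}\label{neg}
\int_{t>0}(\delta_t^2-\delta_s^2)\,dx=\beta^2\Big(\frac{2r^9}9\int A_1A_2'+O(1/\omega)\Big)<0
\end{equation}
for large $\omega$. Fix such an $\omega$. Since $(A_i')^2\le CA_i$, in the coordinates $(a,t)$ we have $\delta_{at}^2\le C\beta\,\delta_{tt}$. So $u_0+\delta$ is convex in the square $Q=\{|s|,|t|\le\rho\}$ for small $\beta$.

Take a small regular value $\eta>0$ of $\delta$, and put $g=u_0+\delta-\eta$ and $\delta^\eta=\max\{\delta-\eta,0\}$. We have $g<u_\ve$ on $\pl Q$. Indeed, for $t<-C\ve$ this follows from $u_\ve\ge-\alpha t/\ve$, for small $|t|$ from the support planes at the points of $S$, and elsewhere from the convergence. So replacing $u_\ve$ by $\max\{u_\ve,g\}$ in $Q$ is an admissible variation, and
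\begin{equation}\label{comp}
0\le\int_{Q\cap\{g>u_\ve\}}\big(f_\ve(\nabla g)-f_\ve(\nabla u_\ve)\big)\,dx .
\end{equation}

For $t>t_0>0$ we can pass to the limit in this integral. In the rest of the domain, $|\xi_s|\le C$ and $\xi_t\le C$ by convexity. Where $\xi_t\ge-\alpha/(2\ve)$, we have $f_\ve(\xi)\ge c\xi_t^2-C|\xi_t|-C\ge-C$. So this part contributes at most $Ct_0+o(1)$ to (\ref{comp}). By (\ref{mid}), the remaining part lies in the layer $|t|\le C\ve$, and there $f_\ve\ge-C/\ve$ by (\ref{layer}). The vertical lines that miss $S$ therefore contribute at most $o(1)$.

On a vertical line through a point of $S$, the remaining part is an interval just below this point. On this interval $\nabla u_\ve=\xi_-(s)+o(1)$. For $\xi_s$ this follows from monotonicity, by comparison with $\xi_-$ at nearby points of $S$ on both sides. For $\xi_t$ it then follows by comparison with the point itself and with a point of its ruling. Hence the interval has length $\ve\,\delta^\eta(s,0)/\alpha+o(\ve)$, and by (\ref{q}) we have $f_\ve=(-\alpha qs+o(1))/\ve$ on it.

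Letting $\ve\to0$ and then $t_0\to0$, we obtain
$$
0\le\int_{t>0}\Big(\pl_tu_0\,\delta^\eta_t-\pl_su_0\,\delta^\eta_s+\tfrac12\big((\delta^\eta_t)^2-(\delta^\eta_s)^2\big)\Big)dx+\int qs\,\delta^\eta(s,0)\,ds .
$$
The function $u_0$ solves the wave equation and $\pl_tu_0(s,0)=qs$, so the terms linear in $\delta^\eta$ cancel. For small $\eta$ the inequality contradicts (\ref{neg}). Lemma \ref{l flux} is proved.
\end{proof}

\subsection{Proof of Proposition \ref{prop}}

Fix a large integer $R$, and let $\ve$ be small. The constants below do not depend on $R$. By Lemma \ref{l flux} at the points with integer $w_s$ and by (\ref{cone}), there is $H$ such that $\Theta\ge c_0$ at all points of height $H$ with $|w_s|\le R$.

Take the segments that cross the line $w_s=-R$ at points where $c_0/4<\Theta<c_0/2$. Their total weight is $c_0/4$. Continue each of them to the right, passing at the corners from a ruling to a jump and back, until the line $w_s=R$ is reached or continuation is impossible. No other segment crosses the resulting polygonal line. So by (F3), $\Theta$ is constant on it up to $o(1)$. Hence the polygonal line stays below the height $H$, and its segments have bounded length.

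Let $\mu_0$ be the weight on the initial segments. Let $\rho_k$ be the density, with respect to $\mu_0$, of the weight of the $k$th segment, with $\rho_k=0$ after an interruption. Each segment of $\cF$ occurs at most once in this process. By (F2) and (F3),
$$
\int\sum_k\rho_k\,d\mu_0\le CR,\qquad\int\sum_k|\rho_{k+1}-\rho_k|\,d\mu_0=o(1),
$$
where the sums stop when the line $w_s=R$ is reached. Thus, on a set of initial segments of weight at least $c_0/8$, all $\rho_k$ exceed $1/2$. Consequently one of the polygonal lines, say $\Lambda$, crosses the strip $|w_s|\le R$ and consists of $N\le CR$ segments.

Let $D$ be the region between $L$ and $\Lambda$ in this strip. The function $\Phi$ is bounded in $D$ and affine on each segment. By (F2) and (F3), the contributions of rulings and jumps to $\int_D\Phi\,d\nu$ cancel up to $o(1)$. The only exceptions are the segments that cross the sides of $D$, and their total weight is at most $c_0+o(1)$. Hence $|\int_D\Phi\,d\nu|\le C$.

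On the other hand, $\Phi=2(\Psi_s+\Psi_t)-z$. So by (\ref{wave}),
$$
4\Phi\,\nu=\big((\pl_{w_t}-\pl_{w_s})\Phi^2+o(1)\big)\,dw .
$$
Since $\Phi=o(1)$ on $L$, the divergence theorem gives $\int_\Lambda\Phi^2\,dz\le C$. Let $\Delta_j$ be the increments of $z$ on the segments of $\Lambda$. The negative ones are $o(1)$, and $\sum\Delta_j\ge R$ for large $R$. As $|d\Phi|=|dz|$ on each segment, we get
$$
\int_\Lambda\Phi^2\,dz\ge\frac1{12}\sum_{\Delta_j>0}\Delta_j^3-o(1)\ge\frac{R^3}{12N^2}-o(1)\ge cR-o(1).
$$
For large $R$ this is a contradiction. Proposition \ref{prop} is proved.

\section{Proofs of Theorems \ref{t1} and \ref{t2}}

\subsection{Theorem \ref{t1}(a) and Theorem \ref{t2}}

By Proposition \ref{prop} and Lemma \ref{l bal}, almost every singular point $x_0\in G$ is a ridge point with $E_\pm>0$ and with two rulings $r_\pm$ satisfying $f''(n,n)>0$. By Lusin's theorem and the density theorem, we may also assume that on both sides of $x_0$ there are arbitrarily close ridge points whose rulings are arbitrarily close to $r_\pm$. We show that such an $x_0$ is a rib point.

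Put the origin at $x_0$ and denote its jump by $[\xi_-^0,\xi_+^0]$. Apply Lemma \ref{l curve}, taking for $\xi^\circ$ the critical point of $\phi$. We regard $\phi$ as a function of $\xi_t$, defined on a slightly larger interval than the jump. Fix a small $l_0>0$ such that both rulings extend beyond $|t|=2l_0$. Let $\eta$ be small; the constants below do not depend on it.

Choose points $\gamma(s_1)$ and $\gamma(s_2)$, $s_1<0<s_2$, as above and very close to $x_0$. On each side of $\gamma$, their rulings bound a thin strip, which we cut off at $|t|=l_0$. Call a segment in one of the two strips {\it full} if it goes from $\gamma$ to $|t|=l_0$ and $u$ is affine on it. The direction and the gradient of a full segment are within $\eta$ of those of $r_+$ or $r_-$.

Let $I$ be the set of $s\in[s_1,s_2]$ such that full segments start at $\gamma(s)$ on both sides. It is closed and contains $s_1$ and $s_2$. We claim that $I=[s_1,s_2]$. Suppose that $(a,b)$ is a gap of $I$, and let $\tau=b-a$.

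Consider, say on the side $+$, the part of the strip between the full segments at $a$ and $b$. At distance $d$ from $\gamma$ its width is at most $C(\tau+\eta d)$. Let $\xi^a$ be the gradient on the segment at $a$. In a small angle around this segment, the inequality $(\xi-\xi^a)\cdot(x-\gamma(a))\ge0$ bounds $\xi_t$ from below. So all subgradients in this angle are close to $\xi^0_+$, if $l_0$ is small. We can thus apply Lemma \ref{l tri}(a) to a triangle whose base lies on this segment and starts at distance $\tau$ from $\gamma(a)$. We also apply it along $r_+$.

It follows that our part of the strip has no extreme points farther than $C\tau$ from $\gamma(a)$. The ends of a ruling are extreme points. So {\it every ruling that starts on $\gamma$ over $(a,b)$ either contains a full segment, or lies in the disc $D$ of radius $C\tau$ around $\gamma(a)$.}

For a ridge point $\gamma(s)$, $s\in(a,b)$, let $\kappa(s)$ be the larger of the two values of $\phi$ at the ends of its jump. At the end where this value is attained,
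$$
E\ge|\phi'|-C\eta\ge c,
$$
by Lemmas \ref{l chord}(b) and \ref{l curve}. Let $j(\lambda)$ be the measure of the set $\{s\in(a,b):\kappa(s)\ge\lambda\}$. Take $\lambda\ge C_1\eta$, with $C_1$ large. By the balance law, the rulings that start at these ends, for $\kappa(s)\ge\lambda$, have mass at least $c\,j(\lambda)$. Their gradients satisfy $\phi(\xi_t)\ge\lambda$. So they contain no full segments, and they lie in $D$.

We now estimate this mass from above by (\ref{slice}). Since $\xi_s$ varies by at most $2\eta$, the term with $d\xi_s$ is at most $C\eta\tau$. On a line $s=\text{const}$ with $s\in(a,b)$, the values of $\xi_t$ off $\gamma$ lie beyond the ends of the jump at $\gamma(s)$. Those with $\phi\ge\lambda$ form a set of measure at most $C\max\{\kappa(s)-\lambda,0\}$. A line with $s\notin[a,b]$ enters our parts of the strips only after crossing a full segment, and so $\phi<\lambda$ there. Thus
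$$
c\,j(\lambda)\le C\int_\lambda^\infty j(\lambda')\,d\lambda'+C\eta\tau .
$$
Since $j$ vanishes for $\lambda>\max\phi$, Gronwall's lemma gives $j(C_1\eta)\le C\eta\tau$.

At the points with $\kappa(s)<C_1\eta$, both ends of the jump are within $C\eta$ of $\xi^0_\pm$. So $E_\pm\ge c$ there. As $s\notin I$, at least one of the two rulings lies in $D$. By (\ref{slice}), the rulings in $D$ with gradients within $C\eta$ of $\xi_\pm^0$ have mass at most $C\eta\tau$. By the balance law, these points also form a set of measure at most $C\eta\tau$. Altogether $\tau\le C\eta\tau$, which is impossible for small $\eta$. The claim is proved.

If two full segments start at the same point, then by Lemma \ref{l tri}(a) the angle between them contains no extreme points other than its vertex. So this angle is filled by full segments. Hence full segments fill both strips. Since there are no straight edges, $u$ is differentiable in the strips off $\gamma$.

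Consider two full segments on one side, starting at $\gamma(s)$ and $\gamma(s')$, with gradients $\xi$ and $\xi'$. In the region between them with $l_0/2<|t|<l_0$, all rulings satisfy $f''(n,n)\ge c$. So $\nu\ge c\,\Delta u$ there, and the mass of this region is at least $c|\xi-\xi'|$. All these rulings end on $\gamma$ between $s$ and $s'$. The balance law therefore gives
$$
|\xi-\xi'|\le C|s-s'| .
$$
Thus the one-sided gradients $\xi_\pm(s)$ are well defined and Lipschitz. The curve $\gamma$ is normal to $\xi_+-\xi_-$, so it is of class $C^{1,1}$. The full segments do not cross and have length at least $l_0/2$. So near $\gamma$ the point $\gamma(s)$ is a Lipschitz function of a point $x$ on its segment, and $\nabla u$ is Lipschitz on each side. Hence $x_0$ is a rib point, and Theorem \ref{t1}(a) is proved.

On any rib, by (\ref{dis}), the equality $m_R=m_J$ reads
$$
\tfrac12\,l_\pm\,f''(\xi_\pm)(n_\pm,n_\pm)\,|\dot\xi_\pm|=E_\pm .
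$$
The vector $\dot\xi_\pm$ is parallel to $n_\pm$, and $\dot\xi_\pm\cdot\dot\gamma\ge0$ by monotonicity. This gives (\ref{EL}), and Theorem \ref{t2} is proved.

\subsection{Theorem \ref{t1}(b)}

Let $U\subset G$ be an open disc without rib points. By Lemmas \ref{l chord} and \ref{l curve}, each ridge point of $G$ lies on an arc of singular points. So by part (a), $U$ contains no ridge points. Conical points are extreme, and exposed points are dense among extreme points. It therefore suffices to show that there is no $x_0\in U$ with $\pl v(\xi)=\{x_0\}$ for some $\xi$.

Suppose that such an $x_0$ exists, and consider the open set $O=\{\xi:\pl v(\xi)\subset U\}$. By the balance law, the rulings with an end in $U$ have no mass. So $B:D^2v=0$ in $O$.

The function $v$ has no extreme points in $O$. Indeed, near such a point $\xi^1$ there is an affine function $h$ for which the set $\{v<h\}$ is nonempty and arbitrarily small. Put $\tilde v=\max\{v,\ h+\ve(\xi^1\cdot\xi)^2\}$ near this set and $\tilde v=v$ elsewhere, with $\ve$ small. Since $f$ is strictly concave in the direction perpendicular to $\xi^1$, we have $B(\xi^1,\xi^1)<0$ near $\xi^1$. By (\ref{dual}), this variation lowers the resistance.

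So for each $\xi\in O$ the set $\pl v(\xi)$ consists of singular points, and it is therefore a single conical point. Thus $O$ is a countable disjoint union of relatively closed sets $O\cap\pl u(x)$. By Sierpi\'nski's theorem, a segment cannot be divided into countably many, and at least two, disjoint nonempty closed sets. Hence $P=\pl u(x_0)$ is two-dimensional and $\pl P\cap O=\emptyset$.

For each $\xi\in\pl P$, then, the set $\pl v(\xi)$ contains a nondegenerate segment starting at $x_0$. Since there are no straight edges, $\pl P$ contains no segments, and $|\xi|\ge1$ on it by (K1). For all but countably many $\xi\in\pl P$, the set $\pl v(\xi)$ is a ruling with an end at $x_0$. These rulings have no mass. By (\ref{dis}), almost every tangent direction $n$ of $\pl P$ satisfies $f''(\xi)(n,n)=0$.

Such a direction forms with the radius an angle $\vartheta$ given by
$$
\tan^2\vartheta=\frac{3|\xi|^2-1}{|\xi|^2+1}.
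$$
There are two smooth fields of these directions, and they are transversal. The tangent to a convex curve turns monotonically, so $\pl P$ consists of finitely many integral arcs of these fields. Along such an arc, the distance $|\xi|\sin\vartheta$ from the origin to the tangent line increases with $|\xi|$, with a positive derivative. This means that the arc bends toward the origin. But $0\notin P$, and the part of $\pl P$ visible from the origin bends away from it. This contradiction proves Theorem \ref{t1}.

\section{Proof of Theorem \ref{t3}}

\subsection{Existence of a rib}

By (K3), $T$ is a compact subset of $\Om$. If there are no ribs, then by Theorem \ref{t1} the body is the convex hull of its base and its nose. Let $h_\Om(\theta)$ and $h_T(\theta)$ be the support functions, and let $e_\theta=(\cos\theta,\sin\theta)$. The graph over $G$ then consists of segments from $\pl T$ to $\pl\Om$ with gradients
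$$
\xi=p(\theta)e_\theta,\qquad p=\frac{M-\min u}{h_\Om-h_T}.
$$
Since $h_T+h_T''\ge0$ and $h_\Om$ is smooth, the function $p$ is semiconvex. So $p'$ tends to zero at a maximum point of $p$. Near this point, $d\xi/d\theta$ is almost perpendicular to $\xi$, and hence $f''(n,n)<0$ on the corresponding rulings. This contradicts Lemma \ref{l bal}(b).

\subsection{The far ends of the rulings}

The measure $m_R$ gives equal weights to the two ends of a ruling, and on the ribs it is equivalent to length. By Lemma \ref{l bal}(c) and Theorem \ref{t1}, for almost every rib point each of its rulings ends at a rib point or on $\pl\Om$. For the same reason, the rulings that end in a set of zero length in $\Om$ start in a set of zero length.

Suppose that a ruling joins two rib points. By Lemma \ref{l tri}(a) and Definition \ref{d rib}, it has a neighborhood whose only extreme points lie on the two ribs. So the neighboring rulings join the same ribs. For the base we have the following analogue.

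\begin{lemma}\label{l base}
Let $\gamma$ be a rib. Let $J$ be the closed set of parameters $s$ for which $\pl v(\xi_+(s))$ meets $\pl\Om$. Suppose that $s_0$ is a density point of $J$ and that $\pl v(\xi_+(s_0))$ is a ruling. Then $s_0$ is an interior point of $J$.
\end{lemma}

\begin{proof}
For $s\in J$, the boundary point in question is $y(s)=\nabla h_\Om(\xi_+(s))$, where $h_\Om$ is now extended as a homogeneous function. It is a Lipschitz function of $s$. Suppose that $J$ has a gap $(a,b)$ very close to $s_0$, and let $\tau=b-a$. The segments $[\gamma(a),y(a)]$ and $[\gamma(b),y(b)]$ bound a strip of width at most $C\tau$.

The difference between $u$ and its support function along the first segment vanishes on this segment. On $\pl\Om$ it is at most $C|x-y(a)|^2$, by (K3). By convexity, $|\nabla u-\xi_+(a)|\le C|x-y(a)|$ in an angle around the segment with vertex $y(a)$. As in Section 4.1, Lemma \ref{l tri}(a) shows that the strip has no extreme points off $\gamma$, except within the distance $C\tau$ of $y(a)$. So the rulings starting over $(a,b)$ end in that small region, inside $\Om$. Their ends have $m_R$-measure at least $c\tau$.

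By the balance law, almost every such end $x$ is a ridge point. One end $\xi$ of its jump is close to $\xi_+(s_0)$. The other end $\xi'$ satisfies
$$
|\xi'|\ge1,\qquad h_\Om(\xi')-\xi'\cdot x\le M-u(x).
$$
The right-hand side of the second inequality is small, so the direction of $\xi'$ is close to that of $\xi$. Fix $\eta>0$. If the gap is close enough to $s_0$, then $|\xi'-\xi|\le\eta$. Indeed, otherwise the jump would be almost radial and $f$ would be strictly convex on it, contrary to (K2). By (\ref{slice}), these jumps have total mass at most $C\eta\tau$. So $c\tau\le C\eta\tau$, which is impossible for small $\eta$. Lemma \ref{l base} is proved.
\end{proof}

\subsection{Higher regularity}

Remove countably many null sets from the ribs. Starting from any of the remaining points, we can follow a ruling, cross the rib at its far end, follow the next ruling, and so on, in both directions. The process either continues indefinitely, or stops on $\pl\Om$ at a ruling to which Lemma \ref{l base} applies. By Section 5.2, any finite part of this chain persists when the starting point moves a little along its rib.

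Let $s$ be the arc length on the initial rib $\gamma_0$. Denote the successive points by $\gamma_j(s)$, the gradient on $[\gamma_j,\gamma_{j+1}]$ by $\xi_j(s)$, and the unit normal to this segment by $n_j$. By (\ref{EL}), the gradient $\xi_j$ is a bi-Lipschitz function of the arc length on each of the two ribs. So all these functions are Lipschitz in $s$, and almost everywhere
$$
\dot\gamma_j\perp(\xi_j-\xi_{j-1}),\qquad\dot\xi_j\parallel n_j,\qquad|\dot\gamma_0|=1,
$$
$$
E(\xi_j,\xi_{j-1})\,|\dot\gamma_j|=\tfrac12|\gamma_{j+1}-\gamma_j|\,f''(\xi_j)(n_j,n_j)\,|\dot\xi_j|=E(\xi_j,\xi_{j+1})\,|\dot\gamma_{j+1}| .
$$
If $\gamma_{j+1}\in\pl\Om$, the last equality is replaced with $\gamma_{j+1}=\nabla h_\Om(\xi_j)$, and similarly at the other end of the chain.

All the coefficients are positive and the orientations are locally constant. So these equations express $\dot\gamma_j$ and $\dot\xi_j$ as smooth functions of the variables $\gamma_i$, $\xi_i$ with $|i|\le|j|+1$. If these variables are of class $C^m$, then $\gamma_j$ and $\xi_j$ are of class $C^{m+1}$. Starting from continuity for $|j|\le k+2$, we conclude that $\gamma_0$, $\gamma_{\pm1}$, $\xi_0$ and $\xi_{-1}$ are of class $C^k$ near the given point.

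The rulings are transversal to $\gamma_0$. Hence, near the given point, the map
$$
(s,\lambda)\mapsto(1-\lambda)\gamma_0(s)+\lambda\gamma_{\pm1}(s),\qquad\lambda\ge0,
$$
is a $C^k$ diffeomorphism onto one side of the rib, up to the rib. In these coordinates $\nabla u$ equals $\xi_0(s)$ or $\xi_{-1}(s)$. Theorem \ref{t3} is proved.

\end{document}
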